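\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tc}{TC}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\std}{STD}
\DeclareMathOperator{\sep}{SEP}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\opt}{opt}
\newcommand{\ep}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{\LARGE On transportation cost spaces isomorphic to $\ell_1$ or $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the metric spaces $M$ whose transportation cost space
$\tc(M)$, also called the Lipschitz-free space, is isomorphic to
$\ell_1$ or $L_1$. We prove the following. (1) The stochastic tree
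distortion of a finite metric space is polynomially equivalent to the
constant with which its transportation cost space factors through
$\ell_1$. (2) For infinite separable $M$, the space $\tc(M)$ is
isomorphic to $\ell_1$ or $L_1$ if and only if $\lip_0(M)$ is
isomorphic to $\ell_\infty$, and if and only if $M$ embeds
stochastically into trees. This answers a question of Baudier and
Schlumprecht. (3) For doubling $M$, these conditions already follow
from an isomorphic embedding of $\tc(M)$ into $L_1$. An embedding with
distortion $D$ yields stochastic tree distortion $O(D\log 2D)$.
\end{abstract}

\section{Introduction}

\subsection{Definitions}

Let $(M,d)$ be a metric space, and let $\1_x$ be the indicator of a
point $x$. A finitely supported real function on $M$ with zero sum can
be written as $\sum a_i(\1_{x_i}-\1_{y_i})$. Its norm is the least
value of $\sum|a_i|d(x_i,y_i)$ over such representations. Completing,
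we obtain the {\it transportation cost space} $\tc(M)$. Its dual is the
space $\lip_0(M)$ of Lipschitz functions vanishing at a base point $O$.
For $N\subset M$, the space $\tc(N)$ is isometrically a subspace of
$\tc(M)$.

Let $M$ be finite. A {\it tree over $M$} is a finite weighted tree $T$
whose vertex set contains $M$ and whose path metric satisfies
$d_T\ge d$ on $M$. We use four parameters.
\begin{itemize}
\item The {\it stochastic tree distortion} $\std(M)$ is the infimum of
$L\ge1$ for which some random tree over $M$ satisfies
$\E d_T(x,y)\le Ld(x,y)$ for all $x,y\in M$. Forbidding vertices
outside $M$ changes it by a factor of at most $8$ \cite{Gup01}.
\item The {\it separation modulus} $\sep(M)$ is the least $\sigma\ge1$
such that, for every $\Delta>0$, some random partition of $M$ into
cells of diameter at most $\Delta$ separates each pair $x,y$ with
probability at most $\sigma d(x,y)/\Delta$.
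\item $\lambda(M)$ is the infimum of $\|\mathcal U\|\|\mathcal V\|$
over operators $\mathcal U:\tc(M)\to\ell_1$ and
$\mathcal V:\ell_1\to\tc(M)$ such that $\mathcal{VU}$ is the identity.
It does not exceed the Banach--Mazur distance from $\tc(M)$ to
$\ell_1^{|M|-1}$.
\item $c_1(\tc(M))$ is the infimal distortion of a linear embedding of
$\tc(M)$ into $\ell_1$. It equals the bi-Lipschitz $L_1$-distortion of
the earth mover's distance on $M$ \cite{NS07,GO26}.
\end{itemize}
For infinite $M$ we follow \cite{AM26} and let $\std(M)$ be the supremum
of $\std(N)$ over finite $N\subset M$. If it is finite, we say that $M$
{\it embeds stochastically into trees}.

A metric space is {\it doubling} with constant $\kappa$ if each ball is
covered by $\kappa$ balls of half the radius. It is {\it purely
$1$-unrectifiable} if it contains no bi-Lipschitz image of a subset of
$\mathbb R$ of positive measure. Balls $B(x,r)$ are closed. We write
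$a\lesssim b$ for $a\le Cb$, where $C$ is absolute, except in
Section~\ref{S:Doubling}, where it may depend on $\kappa$.

\subsection{Motivation and statement of results}

The isometric relations between $\tc(M)$ and $L_1$ are well understood.
Godard \cite{God10} proved that $\tc(M)$ is isometric to a subspace of
an $L_1$-space exactly when $M$ is a subset of an $\mathbb R$-tree.
Ostrovska and Ostrovskii \cite{OO19} characterized the spaces $M$ for
which $\tc(M)$ contains $\ell_1$ isometrically. For finite $M$, they
also represented $\tc(M)$ as the quotient of a weighted $\ell_1$-space
by the cycle space.

The isomorphic problem is to decide when $\tc(M)$ is isomorphic to an
$L_1$-space or to a subspace of one. It is among the main problems of
the subject; see \cite{Gar25} and, for finite spaces,
\cite[Problem~2.6]{DKO20}. Earlier work falls into two groups.

(1) Stochastic embeddings into trees \cite{AKPW95,Bar96,FRT04} give a
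sufficient condition. The inequality $c_1(\tc(M))\le\std(M)$ goes back
to \cite{Cha02,IT03}. Gartland \cite{Gar25} showed that $\tc(M)$ is
isomorphic to $\ell_1$ or $L_1$ whenever an infinite proper space $M$
admits a stochastic embedding into an $\mathbb R$-tree.

(2) Obstructions were found for particular families. These include
Hamming cubes \cite{KN06}, grids \cite{NS07,GO26,GORY26}, and diamond,
Laakso and other recursively defined graphs \cite{DKO20,BGS23,GO26}.
Finite Nagata dimension turned out not to be a necessary condition
\cite{AM26}.

Baudier and Schlumprecht asked whether $\tc(M)$ can be isomorphic to
$\ell_1$ when $M$ does not embed stochastically into trees; see
\cite[Question~1.2]{MT25} and \cite{AM26}, where the question is listed
as open. We show that it cannot. Our results are as follows.\medskip

1) There is an absolute constant $C$ such that
$\std(M)\le C\lambda(M)^C$ for every finite metric space
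(Theorem~\ref{T:Finite}). The bound does not depend on the size or the
dimension of $M$.

2) For infinite separable $M$, the space $\tc(M)$ is isomorphic to
$\ell_1$ if and only if $\std(M)<\infty$ and the completion of $M$ is
purely $1$-unrectifiable. It is isomorphic to $L_1$ if and only if
$\std(M)<\infty$ and the completion is not purely $1$-unrectifiable.
The space $\lip_0(M)$ is isomorphic to $\ell_\infty$ if and only if
$\std(M)<\infty$ (Theorem~\ref{T:Infinite}).

3) For doubling spaces, in particular for all subsets of
$\mathbb R^n$, no projection is needed: if $D=c_1(\tc(M))$, then
$\std(M)\le C_\kappa D\log(2D)$ (Theorem~\ref{T:Doubling}). This gives
an isomorphic version of Godard's theorem for doubling spaces.\medskip

Both estimates come from one construction, described in
Section~\ref{S:Rounds}. A tree is built by repeated partitioning, as in
\cite{Bar96}. Each partition is adapted to a subset already known to be
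tree-like, in the manner of the Whitney-type partitions of \cite{LN05}.
Near this subset a single step passes through many scales at a bounded
price. The hypothesis on $\tc(M)$ is used to bound the average number
of steps.

\section{Random trees built from successive partitions}\label{S:Rounds}

Let $V$ be a finite subset of a metric space $X$, and let
$\sigma=\sep(V)$. Pairs of points of $V$ are called {\it edges}. A
{\it weight} assigns a number $w_{xy}\ge0$ to each edge, and the
{\it cost} of the edge is $w_{xy}d(x,y)$. For $S\subset V$ put
\[
m(S)=\sum_{\{x,y\}\subset S}w_{xy}d(x,y),\qquad
P(S)=\sum_{x\in S,\ y\notin S}w_{xy}.
\]
Let $\opt(w)$ be the infimum of $\sum w_{xy}d_T(x,y)$ over trees $T$
over $V$. By the minimax theorem, $\std(V)$ is the supremum of
$\opt(w)/m(V)$. We call $w$ {\it taut}, with root $o\in V$, if
\begin{equation}\label{E:Taut}
m(S)\le3\diam(S)P(S)\quad\hbox{for all }S\subset V\setminus\{o\}.
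\end{equation}

\begin{lemma}\label{L:Taut}
Let $M$ be finite. If $\opt(w)\le\Lambda m(V)$ for every taut weight on
every $V\subset M$, then $\std(M)\le2\Lambda$.
\end{lemma}

\begin{proof}
We show by induction on $|V|$ that $\opt(w)\le2\Lambda m(V)$ for all
weights. Assume $m(V)>0$. Choose an inclusion-minimal set $S$ with
$m(S)>3\diam(S)P(S)$; the set $V$ satisfies this inequality. Then
$|S|\ge2$. Fix $o\in S$, and replace each edge $xy$ with $x\in S$,
$y\notin S$ by the edges $xo$ and $oy$ of the same weight, discarding
loops. We get a weight $w'$ on $S$ and a weight $w''$ on
$(V\setminus S)\cup\{o\}$. Their total costs are at most
$\frac43m(S)$ and $m(V)-\frac23m(S)$, respectively.

On subsets of $S\setminus\{o\}$ the functions $m$ and $P$ are
unchanged, so $w'$ is taut by minimality. Gluing two trees at $o$ gives
$\opt(w)\le\opt(w')+\opt(w'')\le2\Lambda m(V)$.
\end{proof}

\begin{lemma}\label{L:Round}
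Let $Q\subset V$ have diameter $r>0$. Let $Z\subset X$ be finite and
nonempty, with $\std(Z)\le L$. Put $\rho(x)=\min\{r,d(x,Z)\}$. There
are a random partition of $Q$, points $c_S\in S$ in its cells, and a
random tree $T$ over $\{c_S\}$ with the following properties, where
$S(x)$ is the cell of $x$:
\begin{enumerate}[{\rm (i)}]
\item $\diam S(x)\le\rho(x)/12$ and $\diam T\le4r$;
\item $(\rho(x)+\rho(y))\Pr(S(x)\ne S(y))\lesssim\sigma d(x,y)$;
\item $\E d_T(c_{S(x)},c_{S(y)})\lesssim\sigma Ld(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Points with $\rho=0$ become singletons. Choose $\theta$ uniformly in
$[0,1]$, and partition each layer
$\{2^{k+\theta}\le\rho<2^{k+1+\theta}\}$ as in the definition of
$\sigma$, with $\Delta=2^k/12$. Assertion (ii) is trivial if
$\rho(x)+\rho(y)\le4d(x,y)$. Otherwise $\rho(x)$ and $\rho(y)$ are
comparable, since $\rho$ is $1$-Lipschitz, and each of the two
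operations separates $x,y$ with probability
$\lesssim\sigma d(x,y)/\rho(x)$.

Take an independent random tree over $Z$, and attach each $c_S$ to a
nearest point of $Z$ by an edge of length $d(c_S,Z)$. Root the
resulting tree. Cut it at all depths congruent to a uniformly chosen
number modulo $r$, and join the top point of each piece to a new vertex
by an edge of length $r$. Distances between different pieces now lie
in $[2r,4r]$, so this is a tree over $\{c_S\}$ satisfying (i). A path
of length $t$ is cut with probability at most $t/r$, so expected
distances grow at most fivefold.

If $\rho(x)+\rho(y)\ge r$, then (iii) follows from (i) and (ii).
Otherwise, given a partition separating $x,y$, the expected distance is
$\lesssim L(d(x,y)+\rho(x)+\rho(y))$, and (ii) applies again.
\end{proof}

We call this operation a {\it round} with the set $Z$. The round is
{\it plain} if $Z$ is a single point. A {\it scheme} is a sequence of
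random partitions of $V$, called {\it generations}. Generation $0$ is
$\{V\}$, and each next one is obtained by applying a round to every
cell which is not a singleton. The sets $Z$ may depend on the past and
on additional randomness, but must satisfy $\std(Z)\le L$. Let $W_n$ be
the expected sum of $m(Q)$ over the cells of generation $n$. The
sequence $W_n$ is nonincreasing and eventually zero. Put $W=\sum W_n$.

\begin{lemma}\label{L:Scheme}
A scheme yields a random tree over $V$ with
\[\E d_T(x,y)\lesssim\sigma L\,d(x,y)\,\E n(x,y)\qquad(x\ne y),\]
where $n(x,y)$ is the number of generations in which $x,y$ share a
cell. In particular, $\opt(w)\lesssim\sigma LW$. Moreover,
\begin{equation}\label{E:Boundary}
\E\sum_{Q\text{ in generation }n}\diam(Q)P(Q)
\lesssim\sigma\sum_{i<n}12^{i-n}W_i.
\end{equation}
\end{lemma}

\begin{proof}
Build a tree over each cell $Q$ recursively, by gluing the trees over
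its subcells $S$ to the tree of its round at the points $c_S$. By
induction, this tree has diameter at most $8\diam Q$. Suppose that
$x,y$ are separated by the round applied to a cell of generation $i$.
Their final distance exceeds that of $c_{S(x)}$ and $c_{S(y)}$ by at
most $\rho(x)+\rho(y)$. Their cells in generation $n>i$ have total
diameter at most $12^{i-n}(\rho(x)+\rho(y))$. Apply
Lemma~\ref{L:Round} conditionally on the past and sum over $i$.
\end{proof}

We need two more standard tools. The first is {\it correlated sampling}
\cite{KT02,Cha02}. Given finitely many nonzero finite measures $\nu_x$
on one space, there are random points $\xi_x$ with laws
$\nu_x/\|\nu_x\|$ such that
\begin{equation}\label{E:Sampling}
\Pr(\xi_x\ne\xi_y)\lesssim
\frac{\|\nu_x-\nu_y\|}{\max\{\|\nu_x\|,\|\nu_y\|\}}.
\end{equation}
The second is a form of the rising sun lemma.

\begin{lemma}\label{L:Sun}
Let $f$ be $1$-Lipschitz on $[a,b]$, with
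$f(b)-f(a)\ge2\alpha(b-a)>0$. There is a compact set
$\Gamma\subset[a,b]$ of measure at least $(f(b)-f(a))/2$ such that
$f(t)-f(s)\ge\alpha(t-s)$ whenever $t\in\Gamma$ and $a\le s\le t$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set where $f(t)-\alpha t$ equals its running
maximum. This maximum is $1$-Lipschitz, grows only on $\Gamma$, and has
total increment at least $(f(b)-f(a))/2$.
\end{proof}

From now on, for a finite space $M$, the ambient space $X$ is the
following metric graph. Join every two points $x,y\in M$ by an interval
of length $d(x,y)$, and attach a ray at $O$. With its path metric, $X$
is an unbounded geodesic space containing $M$ isometrically. Integrals
over $X$ are taken with respect to length.

\section{Complemented copies of $\tc(M)$ in $\ell_1$ with finite $M$}

\begin{theorem}\label{T:Finite}
There is an absolute constant $C$ such that every finite metric space
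$M$ with at least two points satisfies
\[\tfrac18\lambda(M)\le\std(M)\le C\lambda(M)^C.\]
\end{theorem}

The left inequality is standard. The transportation cost space of a
weighted tree with vertex set $M$ is isometric to $\ell_1^{|M|-1}$, and
one averages the resulting factorizations. The proof of the right
inequality has three parts.
\begin{itemize}
\item We turn the factorization into a Lipschitz family of flows, and
the flows into random partitions (Step 1).
\item We call a point regular if, near the point, its flow mostly stays
in a cone. Small sets of regular points are tree-like (Steps 2 and 3).
Every path which is not much longer than the distance between its ends
carries many regular points (Step 4).
\item We use sets of regular points in a scheme. For a taut weight,
each use consumes a definite part of the flows, which bounds the
average number of rounds (Step 5).
\end{itemize}

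\noindent{\bf Step 1. Flows and partitions.}
Orient the intervals of $X$. A {\it flow} is a compactly supported step
function on $X$, with the norm of $L_1(X)$. By
\cite[Theorem~3.1]{OO19}, $\tc(M)$ is the quotient, by the cycle space,
of the space of flows constant on each edge of the complete graph. An
operator from $\ell_1$ lifts through this quotient. Hence there are
unit flows $F_x$ from $O$ to $x\in M$ with
$\|F_x-F_y\|\le(\lambda(M)+1)d(x,y)$.

If $x$ lies on the edge $ab$ at distance $td(a,b)$ from $a$, put
\[F_x=(1-t)(F_a+[a,x])+t(F_b+[b,x]),\]
where $[a,x]$ is the unit flow from $a$ to $x$ along the edge. On the
ray put $F_x=F_O+[O,x]$. With $D=\lambda(M)+3$ we have
\begin{equation}\label{E:Lip}
\|F_x-F_y\|\le Dd(x,y)\qquad(x,y\in X).
\end{equation}
After its cycles are removed, the unit flow $F_y-F_x$ is a convex
combination of simple paths. So there is a random simple path $\gamma$
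from $x$ to $y$ with
\begin{equation}\label{E:Path}
\Pr(c\in\gamma)\le|F_x(c)-F_y(c)|
\quad\hbox{for all but finitely many }c\in X.
\end{equation}

For a positive bounded Borel function $\omega$ on $X$, let
$d_\omega(x,y)$ be the infimum of $\int_\gamma\omega$ over paths from
$x$ to $y$, and let $\|F\|_\omega=\int\omega|F|$. By \eqref{E:Path},
$d_\omega(x,y)\le\|F_x-F_y\|_\omega$.

\begin{lemma}\label{L:Partition}
Let $Q\subset X$ be finite, with $\|F_x-F_y\|_\omega\le H$ for
$x,y\in Q$, and let $a>0$. There is a random partition of $Q$ into
cells of $d_\omega$-diameter less than $a$ which separates $x,y$ with
probability $\lesssim\log(2+H/a)\|F_x-F_y\|_\omega/a$.
\end{lemma}

\begin{proof}
Fix $p\in Q$. Let $\mu_x$ be the measure with density
$\omega|F_x-F_p|$, plus an atom of mass $a$ at $p$. Its total mass is at
most $H+a$. By \eqref{E:Path}, it gives mass at least $a/4$ to
$\{d_\omega(x,\cdot)\le a/4\}$. Put
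\[
\ep=(2+H/a)^{-1},\qquad \chi(s)=(\ep^{(4s-1)_+}-\ep)_+,\qquad
\nu_x=\chi(d_\omega(x,\cdot)/a)\,\mu_x.
\]
Then $\|\nu_x\|\ge a/8$, and $\nu_x$ is carried by
$\{d_\omega(x,\cdot)<a/2\}$. The function $\chi\le1$ is monotone and
satisfies $|\chi'|\le4\log(1/\ep)(\chi+\ep)$. Integrating the
difference of the two cutoffs against $\min\{\mu_x,\mu_y\}$, we get
\[
\|\nu_x-\nu_y\|\le\|F_x-F_y\|_\omega+
4\log\frac1\ep\cdot\frac{d_\omega(x,y)}a
\bigl(\|\nu_x\|+\|\nu_y\|+\ep(H+a)\bigr).
\]
Note that $\ep(H+a)\le a$. Apply \eqref{E:Sampling}, and group the
points which have the same sample.
\end{proof}

Take $\omega=1$ and apply the lemma successively with
$a=2^k\Delta,\dots,2\Delta,\Delta$ to the cells already obtained. Each
time we may take $H=2Da$. Summing the probabilities gives
\begin{equation}\label{E:Sep}
\sep(Q)\lesssim D^2\quad\hbox{for every finite }Q\subset X.
\end{equation}
This argument uses the flows $F_x$ only for $x\in Q$.\medskip

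\noindent{\bf Step 2. Trees from a height function.}
The next lemma does not involve the flows.

\begin{lemma}\label{L:Height}
Let $Z$ be a finite metric space, $g:Z\to\mathbb R$ a $1$-Lipschitz
function, and $K,L\ge1$. Call $Y\subset\{g>t\}$ \emph{$t$-narrow} if
\[d(x,y)\le K(g(x)+g(y)-2t)\qquad(x,y\in Y).\]
Suppose that $Z$ is $t_0$-narrow. Suppose also that for each $t>t_0$
there is a random partition of $\{g>t\}$ into $t$-narrow sets, with law
measurable in $t$, whose separation probabilities $\delta_{xy}(t)$
satisfy
\[\int_{t_0}^{\min\{g(x),g(y)\}}\delta_{xy}(t)\,dt\le Ld(x,y).\]
Then $\std(Z)\lesssim K^2L^2$.
\end{lemma}

\begin{proof}
Let $3K\ep$ be the least nonzero distance in $Z$. To an $a$-narrow set
$Y$ and an interval $[a,b]$ we assign a random tree $T(Y,a,b)$ whose
vertices have heights. The root has height $a$, each $x\in Y$ has a
node of height $\min\{g(x),b\}$, and the length of an edge is the
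difference of the heights of its ends.

If $b-a\le\ep$, join all nodes directly to the root. Otherwise choose
$t$ uniformly in the middle third of $[a,b]$. Split $Y\cap\{g>t\}$ into
groups by a fresh sample of the partition at level $t$. In each group
choose a representative with the least value of $g$. Let $Y'$ consist
of the representatives and the points of $Y\cap\{g\le t\}$. Build
$T(Y',a,t)$, and for each group $G$ attach the root of $T(G,t,b)$ at
the node of its representative. The node of a point $x\in G$ in the
resulting tree is its node in $T(G,t,b)$. Let $T=T(Z,t_0,\max g)$.

Fix $x\ne y$ with $g(x)\ge g(y)$. Follow the recursion while $x,y$ are
either in the same group or both in $\{g\le t\}$. The intervals met
contain $g(x)$ and $g(y)$, so by narrowness they are longer than $\ep$.
Hence $x,y$ part at some level $t<g(x)$. Put
\[v=|g(x)-t|+|g(y)-t|\le d(x,y)+2(g(y)-t)_+.\]
In an interval $I$, the density of parting at a level $s<g(y)$ is at
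most $3\delta_{xy}(s)/|I|$, and it vanishes unless $|I|\ge g(y)-s$. The
lengths $|I|$ decrease geometrically, so the sum of $(g(y)-s)/|I|$ over
these intervals is at most $3$. Therefore $\E v\lesssim Ld(x,y)$.

Let $x',y'\in Y'$ be the representatives of $x,y$ at the parting, with
$y'=y$ if $g(y)\le t$. Then
\[d(x,x')+d(y,y')\le2Kv,\qquad |g(x')-t|+|g(y')-t|\le v.\]
Follow $x',y'$ in the construction of $T(Y',a,t)$ while they stay in
the same group. All intervals met have right end $t$. Let $h$ be the
length of the last one. The distance between the nodes of $x',y'$ in
$T(Y',a,t)$ lies in $[h/3,2h]$. Consequently
\[\max\{v,h/3\}\le d_T(x,y)\le v+2h.\]
Narrowness gives $d(x',y')\le K(v+2h)$, and so
$d(x,y)\le9Kd_T(x,y)$.

If $h>\max\{3v,\ep\}$, the level chosen in the last interval lies below
both $g(x')$ and $g(y')$, and the partition at that level separates
them. Each level belongs to at most two of the middle thirds met. Thus,
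conditionally on everything up to the parting of $x,y$,
\[\E h\le3v+\ep+6Ld(x',y')\lesssim Ld(x,y)+KLv.\]
It follows that $\E d_T(x,y)\lesssim KL^2d(x,y)$. Multiply the edge
lengths by $9K$.
\end{proof}

\noindent{\bf Step 3. Regular points.}
Fix $q\in X$ and replace every $F_x$ by $F_x-F_q$. This does not change
the differences $F_x-F_y$. Fix $K,R\ge1$. For $z\in X$ let
$g=d(z,\cdot)$. This function has finite level sets and $|g'|=1$ almost
everywhere. Define a cone $C_x$ and a measure $n_x$ by
\[
C_x=\{c:d(x,c)\le K|g(c)-g(x)|\},\qquad
n_x(E)=\int_{E\setminus C_x}\frac{|F_x(c)|}{d(x,c)}\,dc.
\]
We call $x$ {\it $(z,u)$-regular} if $d(x,q)>u$ and
$n_x(B(x,u))\le R$.

\begin{lemma}\label{L:Regular}
If $G$ is a finite set of $(z,u)$-regular points and
$\diam G\le u/(8K)$, then $\std(G)\lesssim(DKR)^5$.
\end{lemma}

\begin{proof}
Let $S\subset G$ have diameter $r>0$. For $x\in S$ let $s(x)$ be the
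least $s\ge0$ such that
\begin{equation}\label{E:Annulus}
n_x\{c:Ks\le d(x,c)\le4Kr\}\le\frac1{10K}.
\end{equation}
Let $a_x^\pm(v)$ be the sum of $|F_x(c)|$ over the points
$c\in B(x,2Kv)$ with $g(c)=g(x)\pm v$. We claim that
\begin{equation}\label{E:Flux}
a_x^-(v_-)+a_x^+(v_+)\ge\tfrac12
\end{equation}
for all $v_-,v_+\in(s(x),2r]$ outside a finite set.

To see this, put $v_0=\min\{v_-,v_+\}$ and
\[\psi(c)=\frac{d(x,c)}{K\max\{v_0,|g(c)-g(x)|\}}.\]
Follow the random path \eqref{E:Path} from $x$ to $q$ until it reaches
one of the levels $g(x)\pm v_\pm$ or a point with $\psi=2$. Until then
it stays in $B(x,4Kr)$, so it stops before $q$. It stops at one of the
two levels with probability at most $a_x^-(v_-)+a_x^+(v_+)$. Otherwise
it contains an arc along which $\psi$ passes from $1$ to $2$ through
intermediate values. The interior of this arc lies outside $C_x$ and in
the annulus \eqref{E:Annulus}. There $|(\log\psi)'|\le3K/d(x,c)$, so
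the integral of $1/d(x,c)$ over the arc exceeds $1/(5K)$. By
\eqref{E:Path} and \eqref{E:Annulus}, this case has probability at most
$1/2$. This proves \eqref{E:Flux}.

It follows that $S=S^-\cup S^+$, where $S^\pm$ is the set of $x$ with
$a_x^\pm\ge1/4$ almost everywhere on $(s(x),2r]$. Go through $S^\pm$ in
order of increasing $s(x)$, and keep $x$ if it is at distance at least
$s(x)$ from all points kept before. We get a set $Z^\pm$ such that
$d(x,Z^\pm)\le s(x)$ on $S^\pm$, and $d(x,y)\ge\max\{s(x),s(y)\}$ for
distinct $x,y\in Z^\pm$.

We apply Lemma~\ref{L:Height} to $Z^-$, with $3K$ in place of $K$ and
$t_0=\min_Sg-r$. Let $\chi$ equal $1$ on $[0,2]$, vanish on
$[3,\infty)$, and be affine on $[2,3]$. For $t>t_0$ write $v_x=g(x)-t$,
so that $v_x\le2r$. If $v_x>s(x)$, let $\nu_x^t$ be the measure on
$\{g=t\}$ with masses
\[|F_x(c)|\,\chi\bigl(d(x,c)/(Kv_x)\bigr).\]
For almost every $t$ these measures have mass at least $1/4$. Group the
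corresponding points by correlated sampling. Points with
$0<v_x\le s(x)$ become singletons, as do all points at exceptional
levels. The cells are $t$-narrow.

Fix distinct $x,y\in Z^-$. Levels with $v_x\le10d(x,y)$ contribute at
most $10d(x,y)$ to $\int\delta_{xy}$. At the other levels both measures
are defined. Their cutoffs agree unless $Kv_x<d(x,c)\le4Kv_x$. In that
case $c\in B(x,u)\setminus C_x$, and the cutoffs differ by
$\lesssim d(x,y)/v_x\lesssim Kd(x,y)/d(x,c)$. Since $|g'|=1$,
integration over these levels gives
\[
\int\|\nu_x^t-\nu_y^t\|\,dt
\lesssim\|F_x-F_y\|+Kd(x,y)n_x(B(x,u))\le(D+KR)d(x,y).
\]
Thus $\std(Z^-)\lesssim K^2(D+KR)^2$. Using $-g$, we get the same bound
for $Z^+$.

Now run a scheme on $G$. To each cell $S$ of an even generation apply a
round with $Z^-$, and to the resulting cells apply rounds with $Z^+$.
If one of these sets is empty, use a plain round instead. The new cell
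of $x$ has diameter at most $s(x)/12$. If $s(x)=0$, it is a singleton.
If $s(x)>0$, equality holds in \eqref{E:Annulus}, and all later annuli
for $x$ are disjoint from this one. So every cell is a singleton after
at most $10KR+1$ pairs of rounds. Lemma~\ref{L:Scheme} and
\eqref{E:Sep} complete the proof.
\end{proof}

\noindent{\bf Step 4. Regular points on paths.}
Let $A=\lceil C_0D^2\rceil$, where $C_0$ is a large absolute constant.
Put $K=A^3$, $R=A^{15}$ and $N=A^{20}$. For $Q\subset M$ let
\[\widehat Q=\{c\in X:d(c,Q)\le A\diam Q\}.\]
When dealing with a single set $Q$, we rescale so that $\diam Q=1$, and
we choose $q$ with $d(q,Q)=2A$. For $1\le j\le N$ define four scales
$v_j<u_j<U_j<b_j$ by
\[
b_j=A^{-17j},\qquad U_j=A^{-5}b_j,\qquad u_j=A^{-9}U_j,\qquad
v_j=A^{-3}u_j=b_{j+1}.
\]
Let $E_j(c)$ be the set of $z\in B(c,2U_j)$ for which $c$ is
$(z,u_j)$-regular. For $c\in\widehat Q$ put
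\[
\pi_j(c)=\frac{\bigl(\int_{E_j(c)}|F_c|-Du_j\bigr)_+}
{\int_{B(c,4U_j)}|F_c|+Du_j},\qquad
\pi(c)=\frac1N\sum_{j=1}^N\pi_j(c),
\]
and let $\pi=0$ outside $\widehat Q$. This is a Borel function with
values in $[0,1]$. By \eqref{E:Lip}, it has the following property.
\begin{itemize}
\item[$(*)$] Let $x'\in Q$. Choose $j$ uniformly, and then choose
$z\in B(x',3U_j)$ with density proportional to $|F_{x'}|$. Then each
$c\in B(x',u_N)$ is $(z,u_j)$-regular with probability at least
$\pi(c)$.
\end{itemize}

\begin{lemma}\label{L:Many}
If a simple path $\gamma$ starts in $Q$, has length at most $A$, and
has ends at distance at least $1/A$, then $\int_\gamma\pi\ge A^{-10}$.
\end{lemma}

\begin{proof}
Parametrize $\gamma$ by arc length on $[0,\ell]$. Let $\zeta$ be the
lattice supremum in $L_1(X)$ of the functions $|F_{\gamma(t)}|$. By
\eqref{E:Lip}, $\int\zeta\le\|F_{\gamma(0)}\|+D\ell\lesssim A^2$.
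Apply Lemma~\ref{L:Sun} to $d(\gamma(0),\gamma(\cdot))$ with
$\alpha=1/(2A^2)$. We get a set $\Gamma$ of measure at least $1/(2A)$
such that
\begin{equation}\label{E:CoLip}
d(\gamma(s),\gamma(t))\ge\alpha(t-s)\qquad(t\in\Gamma,\ 0\le s\le t).
\end{equation}
By Fubini's theorem, for $t$ uniform in $\Gamma$ and any function
$\xi\ge0$,
\begin{equation}\label{E:Average}
\E\int_{B(\gamma(t),s)}\xi\le8A^3s\int\xi.
\end{equation}

We first find a scale at which $\gamma$ is nearly straight and $\zeta$
is concentrated near $\gamma$. As in Jones's traveling salesman theorem
\cite{Jon90}, we compare lengths of inscribed polygons. A
{\it $j$-block} is an interval $[kb_j,(k+1)b_j]\subset[0,\ell]$, with
$k$ an integer. Its {\it excess} is the length of the polygon inscribed
in this part of $\gamma$ with parameter step $v_j$, minus the distance
between the ends. By telescoping, the sum of the excesses of all blocks,
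over all $j$, is at most $\ell\le A$.

Choose $t\in\Gamma$ and $j$ uniformly and independently. Write
$x=\gamma(t)$, and omit the index $j$ from the scales. Call $(t,j)$
{\it good} if:
\begin{enumerate}[(i)]
\item $\int_{B(x,s)}\zeta\le A^6s$ for $s=3u$ and $s=5U$;
\item the integral of $\zeta$ over the points of $B(x,U)$ farther than
$v$ from $\gamma(\Gamma)$ is at most $U/4$;
\item $[t-4A^2U,t+4A^2U]$ lies in one $j$-block;
\item this block has excess at most $v$.
\end{enumerate}
Each condition fails with probability $\lesssim1/A$. For (i), use
\eqref{E:Average}. For (ii), use \eqref{E:Average} and the disjointness
of the sets $\{b_{j+1}<d(\cdot,\gamma(\Gamma))\le b_j\}$. The times
violating (iii) have measure $\lesssim A^3U/b+b\lesssim A^{-2}$. The
blocks violating (iv) have total length at most $A^{17}\ell/N\le A^{-2}$
on average over $j$. So $(t,j)$ is good with probability at least $1/2$.

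Fix a good pair and put $J=[t-u,t]$. Let $E$ consist of the points of
$B(x,U)\setminus B(x,3u)$ within distance $v$ of $\gamma(\Gamma)$. By
\eqref{E:Path}, $\int_{B(x,U)}|F_x|\ge U$. So (i) and (ii) give
\begin{equation}\label{E:MassE}
\int_E|F_x|\ge U/2.
\end{equation}
We claim that, for each $z\in E$, the times $s\in J$ at which
$\gamma(s)$ is $(z,u)$-regular have measure at least $\alpha u/8$.

Choose $t'\in\Gamma$ with $d(z,\gamma(t'))\le v$. Then $t'\notin J$,
and $|t-t'|\le4A^2U$ by \eqref{E:CoLip}. Thus $t'$, $t-u$ and $t$ lie
in one block. For times $s_1<s_2<s_3$ in this block, rounding to
multiples of $v$ and using (iv) gives
\[
d(\gamma(s_1),\gamma(s_2))+d(\gamma(s_2),\gamma(s_3))
\le d(\gamma(s_1),\gamma(s_3))+7v.
\]
Together with \eqref{E:CoLip}, this shows that $g=d(z,\cdot)$ satisfies
\[|g(\gamma(t))-g(\gamma(t-u))|\ge\alpha u-9v\ge\alpha u/2.\]
By Lemma~\ref{L:Sun}, there is a compact set $\Gamma_z\subset J$ of
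measure at least $\alpha u/4$ on which
\[|g(\gamma(s))-g(\gamma(s'))|\ge\frac\alpha4|s-s'|\ge\frac4K|s-s'|.\]
Let $c\in X$, $\delta=d(c,\gamma(\Gamma_z))$ and
$y\in\gamma(\Gamma_z)$. If $d(y,c)\ge K\delta$, then
\[|g(c)-g(y)|\ge\frac4K(d(y,c)-\delta)-\delta\ge\frac{d(y,c)}K.\]
Hence $c\notin C_y$ forces $\delta\le d(y,c)<K\delta$. For a fixed $c$,
the times in $\Gamma_z$ at which this happens have measure at most
$K^2\delta$. By Fubini's theorem and (i),
\[
\int_{\Gamma_z}n_{\gamma(s)}(B(\gamma(s),u))\,ds
\le K^2\int_{B(x,2u)}\zeta\le3A^{12}u.
\]
Since $R=A^{15}$, Markov's inequality proves the claim.

For $c\in\gamma(J)$ we have $\|F_c-F_x\|\le Du$, $E\subset B(c,2U)$ and
$B(c,4U)\subset B(x,5U)$. The claim, \eqref{E:MassE} and (i) now give
\[
\int_J\pi_j(\gamma(s))\,ds\ge
\frac{\alpha uU/16-2Du^2}{6A^6U}\gtrsim A^{-8}u.
\]
Integrate over the good times $t$, divide by $u$, and average over $j$.
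We obtain $\int_\gamma\pi\gtrsim A^{-8}|\Gamma|\gtrsim A^{-9}$, which
suffices when $C_0$ is large.
\end{proof}

\noindent{\bf Step 5. Counting the rounds.}
Let $w$ be a taut weight on $V\subset M$, with root $o$. Our scheme
starts with a round with $Z=\{o\}$, after which $o$ is a singleton. It
continues in {\it phases}. For a cell $Q$, rescaled to diameter $1$,
put $\ep=u_N/(32K)$. The phase applied to $Q$ has three stages.
\begin{enumerate}[(1)]
\item Apply plain rounds to make all diameters at most $\ep$.
\item In each resulting cell $S$ fix a point $x'$, and choose $j$ and
$z$ as in $(*)$. Let $G$ be the set of $(z,u_j)$-regular points of
$B(x',2\ep)$. Apply a round with a finite set $Z\subset G$ which nearly
attains the distances $d(x,G)$, $x\in S$. If the approximation is close
enough, the new cell of each $x$ has diameter at most $d(x,G)$. If $G$
is empty, use a plain round.
\item Apply plain rounds to reduce all diameters by a further factor of
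$2A$.
\end{enumerate}
We may take every phase to have the same number $n_0\lesssim A^{21}$ of
rounds. By Lemma~\ref{L:Regular}, all sets used satisfy
$\std(Z)\le L$, where $L\lesssim(DKR)^5$.

Let $Q'(x)\subset Q$ be the cell of $x$ at the end of the phase. Its
diameter is at most $\min\{\ep,d(x,G)\}/(2A)$. So a point $c\ne x$ lies
outside $\widehat{Q'(x)}$ whenever $d(x,c)\ge\ep$ or $c\in G$. By
$(*)$,
\[\Pr\bigl(c\notin\widehat{Q'(x)}\bigr)\ge\pi(c)\qquad(c\ne x).\]
Also $\widehat{Q'(x)}\subset\widehat Q$. Define
\[
\Phi(Q)=\sum_{\{x,y\}\subset Q}w_{xy}\int_{\widehat Q}|F_x-F_y|,\qquad
\Psi(Q)=\sum_{\{x,y\}\subset Q}w_{xy}\int\pi|F_x-F_y|.
\]
The expected sum of $\Phi$ over the cells produced by the phase is
then at most $\Phi(Q)-\Psi(Q)$. Let $\sum^*$ denote summation over all
cells to which a phase is applied. Telescoping and \eqref{E:Lip} give
\begin{equation}\label{E:Potential}
\E\sum\nolimits^*\Psi(Q)\le Dm(V).
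\end{equation}

Tautness gives a lower bound for $\Psi$. Let $\diam Q=1$,
$\omega=\pi+A^{-11}$ and $a=A^{-10}$. If $x,y\in Q$ and
$d(x,y)\ge1/A$, then $d_\omega(x,y)\ge a$. Indeed,
Lemma~\ref{L:Many} covers paths of length at most $A$, and the constant
term covers longer ones. By Lemma~\ref{L:Partition} with $H=2D$, some
partition of $Q$ into sets of diameter at most $1/A$ separates edges of
total weight
\[f\lesssim\log A\,\bigl(A^{10}\Psi(Q)+Dm(Q)/A\bigr).\]
These edges have total cost at most $f$. Applying \eqref{E:Taut} to the
parts, we get
\[m(Q)\le\frac3A(P(Q)+2f)+f.\]
The quantity $D\log A/A$ is small, so we can absorb the term containing
$m(Q)$. Undoing the rescaling, we obtain
\[m(Q)\lesssim A^{-1}\diam(Q)P(Q)+A^{11}\Psi(Q).\]

Put $W^*=\E\sum^*m(Q)=\sum_{k\ge0}W_{1+kn_0}$. By \eqref{E:Boundary}
and the monotonicity of $W_n$, we have
$\E\sum^*\diam(Q)P(Q)\lesssim\sigma(m(V)+W^*)$. With \eqref{E:Sep} and
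\eqref{E:Potential}, this gives
\[W^*\lesssim\frac{D^2}A(m(V)+W^*)+A^{12}m(V).\]
For large $C_0$ we conclude that $W^*\lesssim A^{12}m(V)$. Since
$W\le m(V)+n_0W^*$, Lemma~\ref{L:Scheme} gives
$\opt(w)\lesssim D^2(DKR)^5A^{33}m(V)$. The coefficient is bounded by a
polynomial in $D$, and Lemma~\ref{L:Taut} completes the proof of
Theorem~\ref{T:Finite}.\qed

\begin{remark}
In computer science, a family of flows satisfying \eqref{E:Lip} is
called a $D$-competitive $\ell_1$-oblivious routing; see, for example,
\cite{KPR25}. Random trees give such routings. We have shown,
conversely, that every such routing gives a random tree whose expected
stretch is polynomial in $D$.
\end{remark}

\section{Isomorphisms of $\tc(M)$ with $\ell_1$ and $L_1$ for
infinite $M$}

A Banach space is an {\it $\mathcal L_1$-space} if, for some $\lambda$,
each finite-dimensional subspace lies in a subspace which is
$\lambda$-isomorphic to some $\ell_1^n$.

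\begin{theorem}\label{T:Infinite}
For an infinite separable metric space $M$ the following are
equivalent:
\begin{enumerate}[{\rm (a)}]
\item $\std(M)<\infty$;
\item $\tc(M)$ is isomorphic to a complemented subspace of an
$L_1$-space;
\item $\tc(M)$ is isomorphic to $\ell_1$ or to $L_1$;
\item $\lip_0(M)$ is isomorphic to $\ell_\infty$;
\item $\tc(M)$ is an $\mathcal L_1$-space.
\end{enumerate}
Under these conditions, $\tc(M)$ is isomorphic to $\ell_1$ if and only
if the completion of $M$ is purely $1$-unrectifiable.
\end{theorem}

\begin{proof}
The implication (b)$\Rightarrow$(c) and the last sentence are due to
Gartland \cite[Section~2.3]{Gar25}, who builds on \cite{AGPP22}. Next,
(c)$\Rightarrow$(d) because $L_\infty$ is isomorphic to $\ell_\infty$.
Also (d)$\Rightarrow$(e), because a space with injective dual is an
$\mathcal L_1$-space \cite{LR69}.\medskip

(e)$\Rightarrow$(a). Let $N\subset M$ be finite and contain $O$. There
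are vectors $e_1,\dots,e_n$ in the unit ball of $\tc(M)$ whose span
contains $\tc(N)$ and which satisfy
$\sum|a_i|\le\lambda\|\sum a_ie_i\|$. For $x\in N$ write
$\1_x-\1_O=\sum a_i(x)e_i$. Approximate the $e_i$ by vectors of the
unit ball supported in a finite set $N'\supset N$, and lift these to
flows $f_i$ of norm at most $1$ in the complete graph on $N'$. Adding
small correcting flows to $\sum a_i(x)f_i$, we get unit flows $F_x$
from $O$ to $x$ with
\[\|F_x-F_y\|\le2\lambda d(x,y)\qquad(x,y\in N).\]
This has two consequences. First, the inclusion $\tc(N)\to\tc(N')$
factors through $\ell_1$ with constant $2\lambda$. Second,
$\sep(N)\lesssim\lambda^2$, by the proof of \eqref{E:Sep}.

The second conclusion holds for every finite subset of $M$, and hence
for $N'$. Apply Lemma~\ref{L:Round} with $Q=N'$ and $Z=N$, and send
each cell $S$ to a point of $N$ nearest to $c_S$. This is a random
retraction $p:N'\to N$ with
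$\E d(p(x),p(y))\lesssim\lambda^2d(x,y)$. Its expectation induces a
projection of $\tc(N')$ onto $\tc(N)$ of norm $\lesssim\lambda^2$. Thus
$\lambda(N)\lesssim\lambda^3$, and Theorem~\ref{T:Finite} gives
(a).\medskip

(a)$\Rightarrow$(b). This extends \cite[Theorem~A]{Gar25} to spaces
which need not be proper. Let $O=x_0,x_1,\dots$ be a dense sequence of
distinct points, and let $L>\std(M)$. Take random trees over its
initial segments. By tightness and Fatou's lemma, a subsequence of
their metrics converges in law to a random metric $d_\omega$ on
$\{x_n\}$, $\omega\in\Omega$, with $d_\omega\ge d$ and
$\E d_\omega\le Ld$. Here we may take
$\Omega\subset\mathbb R^{\mathbb N\times\mathbb N}$.

The metric $d_\omega$ satisfies the four-point condition, so it spans
an $\mathbb R$-tree $T_\omega=\bigcup_n[x_0,x_n]$. Parametrize the part
of each arc not covered by earlier arcs by the distance from $x_0$.
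This identifies $Y=\{(\omega,t):t\in T_\omega\}$ with a measurable
subset of $\Omega\times\mathbb N\times\mathbb R$. Sending
$\1_{x_n}-\1_{x_0}$ to the indicator of
$\{(\omega,t):t\in[x_0,x_n]\}$ defines an operator
$\mathcal U:\tc(M)\to L_1(Y)$ of norm at most $L$.

A $1$-Lipschitz map from a subset of an $\mathbb R$-tree into a Banach
space has a $C$-Lipschitz extension to the tree, with $C$ absolute
\cite{Mat90,LN05}. Extend $x_n\mapsto\1_{x_n}-\1_{x_0}$ to
$f_\omega:T_\omega\to\tc(M)$. An extension is determined by its values
at the points dividing the arcs $[x_0,x_n]$ in rational ratios. The
admissible sequences of values form a Borel subset of
$\Omega\times\tc(M)^{\mathbb N}$. By the Jankov--von Neumann theorem
\cite[Theorem~18.1]{Kec95}, we can choose $f_\omega$ measurably in
$\omega$.

Since $\tc(T_\omega)=L_1(T_\omega)$ \cite{God10}, there is an operator
$\mathcal V_\omega:L_1(T_\omega)\to\tc(M)$ of norm at most $C$ which
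sends the indicator of $[x_0,t]$ to $f_\omega(t)$. The operator
$\mathcal Vh=\E\,\mathcal V_\omega h(\omega,\cdot)$ is a bounded left
inverse of $\mathcal U$.
\end{proof}

\begin{remark}
Condition (a) passes to subsets. So if $\tc(M)$ is isomorphic to
$\ell_1$, the same is true of $\tc(N)$ for every infinite $N\subset M$.
\end{remark}

\section{Embeddings of $\tc(M)$ into $L_1$ for doubling $M$}
\label{S:Doubling}

\begin{theorem}\label{T:Doubling}
Let $M$ be a finite metric space with at least two points and doubling
constant $\kappa$, and let $D=c_1(\tc(M))$. Then
\[D\le\std(M)\le C_\kappa D\log(2D).\]
\end{theorem}

The left inequality is that of \cite{Cha02,IT03}. For the right one we
again bound $W$ for a taut weight $w$ on $V\subset M$, with root $o$.
Define the {\it density} of a set with at least two points by
$\theta(Q)=m(Q)/\diam Q$. We show that a suitable round halves the
density, for good, on a fixed fraction of the cost. We then use the
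embedding to bound the average number of halvings.

In all rounds we use the usual partitions of a doubling space
\cite{GKL03}. They are obtained by successively removing balls centered
at the points of a $\Delta/4$-net, with a common radius uniform in
$[\Delta/4,\Delta/2]$. They split a ball of radius $t$ with probability
$\lesssim t/\Delta$. So $\sigma\lesssim1$, and a round applied to $Q$
splits $B(x,t)\cap Q$ with probability $\lesssim t/\rho(x)$.

Let $\ep>0$ be a small constant, chosen below. Call $x\in Q$
{\it shallow} if $d(x,V\setminus Q)\le\ep\diam Q$. Let $m_\ep(Q)$ be
the total cost of the edges of $Q$ with a shallow end. If $x$ is
shallow in generation $n$, then for some $i<n$ the round applied in
generation $i$ split $B(x,12^{i-n}\ep\rho(x))$. Together with
\eqref{E:Boundary}, this shows that every scheme satisfies
\[\E\sum_Qm_\ep(Q)\lesssim\ep W,\qquad
\E\sum_Q\diam(Q)P(Q)\lesssim W,\]
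where the sums run over all generations.

As before, the first round has $Z=\{o\}$. Call a cell $Q\ne V$
{\it good} if
\[m(Q)>0,\qquad\diam(Q)P(Q)\le C_1m(Q),\qquad m_\ep(Q)\le C_1\ep m(Q).\]
For a large constant $C_1$, independent of $\ep$, the preceding
estimates give
\begin{equation}\label{E:Good}
W\le2m(V)+2\,\E\sum_{Q\text{ good}}m(Q).
\end{equation}

\begin{lemma}\label{L:Flow}
Suppose that $\ep$ is small enough in terms of $\kappa$. Each good cell
$Q$ of diameter $r$ carries a random simple path $\gamma$, made of
edges of $Q$, with $\Pr(e\in\gamma)\lesssim w_e/\theta(Q)$ for every
edge $e$. This path has length $\lesssim r$, its ends are at distance
$\gtrsim r$, and it has a vertex which is not shallow.
\end{lemma}

\begin{proof}
Let $\eta=1/(24C_1)$, and let $x_1,\dots,x_n$ be an $\eta r$-net of
$Q$, with $n\lesssim1$. Among the subsets of $Q$ containing
$B(x_i,\eta r)\cap Q$ and contained in $B(x_i,2\eta r)$, choose $A_i$
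to minimize the weight $f_i$ of the edges joining it to the rest of
$Q$. The sets $A_i\setminus\bigcup_{k<i}A_k$ partition $Q$ and have
diameter at most $4\eta r$. By \eqref{E:Taut},
\[
m(Q)\le12\eta r\Bigl(P(Q)+2\sum f_i\Bigr)+r\sum f_i
\le\frac{m(Q)}2+2r\sum f_i.
\]
So $f_i\gtrsim\theta(Q)$ for some $i$. The max-flow min-cut theorem
gives a random simple path in $Q$, with ends at distance at least
$\eta r$, such that $\Pr(e\in\gamma)\le w_e/f_i$. Its expected length
is $\lesssim r$. The expected length of its edges with a shallow end is
$\lesssim\ep r$. For small $\ep$, the remaining requirements therefore
hold with probability at least $1/2$, and we condition on them.
\end{proof}

\begin{lemma}\label{L:Absorb}
For a good cell $Q$ there is a random set $Z$, with
$\std(Z)\lesssim1$, whose round has the following property. The edges
of $Q$ which lie in no later cell of density at least $\theta(Q)/2$
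have expected total cost $\gtrsim m(Q)$.
\end{lemma}

\begin{proof}
Write $r=\diam Q$ and $\theta=\theta(Q)$. Regard the path of
Lemma~\ref{L:Flow} as a curve in $X$, and apply Lemma~\ref{L:Sun} to the
distance from its starting point. We get a compact set
$\Gamma\subset\gamma$ of length $\gtrsim r$ on which the arc length
parameter is bi-Lipschitz with constant $\lesssim1$. In particular,
$\Gamma$ meets each ball of radius $s$ in length $\lesssim s$. Let $Z$
consist of a nearest point of $\Gamma$ for each point of $Q$. Then
$\std(Z)\lesssim1$.

Let $\mu$ be the measure on $X$ with density $w_e$ on each edge $e$ of
$Q$. Its mass is $m(Q)$. Let $\mu'$ be a small constant times $\theta$
times the expected length measure on $\Gamma$. By Lemma~\ref{L:Flow},
$\mu'\le\mu$ and $\mu'(X)\ge2\beta m(Q)$ for some $\beta\gtrsim1$. Let
$Y$ be the set of $y\in X$ such that
\[\mu'(B(y,5s))\ge\beta\mu(B(y,s))\qquad(0<s\le2r).\]
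By the Vitali covering lemma, $\mu'(X\setminus Y)\le\beta m(Q)$. Hence
the edges of $Q$ meeting $Y$ have total cost at least $\beta m(Q)$.

Let $e$ be such an edge and $y\in e\cap Y$. Let $s$ be the least
diameter of a set $S\subset Q$ which contains both ends of $e$ and has
$\theta(S)\ge\theta/2$. The edges of $S$ lie in $B(y,2s)$, so
\[\mu'(B(y,10s))\ge\beta m(S)\gtrsim\theta s.\]
Therefore $\Gamma$ meets $B(y,10s)$ with probability $\gtrsim1$. In
that event both ends of $e$ are within $11s$ of $Z$, so their new cells
have diameter less than $s$. By the choice of $s$, no later cell
containing $e$ has density at least $\theta/2$.
\end{proof}

Our scheme uses these rounds for good cells, and plain rounds for the
other cells after generation $0$. A good cell has {\it class $k$} if
$2^k\le\theta(Q)<2^{k+1}$. Let $\mathcal A_k$ be the family of maximal
good cells of class $k$; they are pairwise disjoint. For a given edge
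and a given $k$, the event in Lemma~\ref{L:Absorb} occurs for at most
one good cell of class $k$. Hence
\begin{equation}\label{E:Classes}
\E\sum_{Q\text{ good}}m(Q)\lesssim\E\sum_k\sum_{Q\in\mathcal A_k}m(Q).
\end{equation}
The embedding is used only in the next lemma. Its test with random
signs follows the line of \cite{Kis75,NS07,GO26}. Here the tests are
grouped by density instead of scale.

\begin{lemma}\label{L:Test}
For every outcome of the scheme,
\[\sum_k\sum_{Q\in\mathcal A_k}m(Q)\lesssim D\log(2D)\,m(V).\]
\end{lemma}

\begin{proof}
Take a noncontracting linear map $\tc(V)\to\ell_1$ of norm at most
$2D$. Its coordinates are functions on $V$. Decomposing them into
indicators of level sets, we get a measure $\nu$ on the subsets of $V$
such that, writing $h(A)=\sum_{x\in A}h(x)$ for $h\in\tc(V)$,
\begin{equation}\label{E:Cuts}
\|h\|\le\int|h(A)|\,d\nu(A),\qquad
\nu\{A:A\hbox{ separates }x,y\}\le2Dd(x,y).
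\end{equation}
In particular, $\int P(A)\,d\nu\le2Dm(V)$.

Fix $k$. For $Q\in\mathcal A_k$ write $r_Q=\diam Q$. Let $x_Q$ be a
vertex of the path of Lemma~\ref{L:Flow} which is not shallow, and let
$y_Q$ be the end of the path farther from $x_Q$. For small $\ep$ we
have $d(x_Q,y_Q)\ge\ep r_Q$. Let $\delta=\ep/(64D)$. Partition $Q$ into
at most $n$ sets of diameter at most $\delta r_Q$, where $n$ is
independent of $Q$ and $\log n\lesssim\log(2D)$. The {\it type} of
$(x_Q,y_Q)$ is the ordered pair of sets containing these points. Types
of probability less than $1/(2n^2)$ have total probability at most
$1/2$, and we condition on avoiding them.

Let $p_Q(A)$ be the probability that $A$ separates $x_Q,y_Q$. A set
which does so cuts an edge of the path. The cells are disjoint, so
\begin{equation}\label{E:Load}
p(A):=\sum_{Q\in\mathcal A_k}p_Q(A)\lesssim2^{-k}P(A).
\end{equation}

Call $A$ {\it small} if $P(A)\le2^k/H$. Here $H$ is a constant multiple
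of $n^2$, chosen so that small sets have $p(A)\le1/(4n^2)$. Given the
type, a small set separates $x_Q,y_Q$ with probability at most $1/2$.
Let $(x',y')$ be a conditionally independent copy of $(x_Q,y_Q)$ given
the type. With probability at least $p_Q(A)/2$, a small set $A$
separates $x_Q,y_Q$ but not $x',y'$. It then separates $x_Q$ from $x'$,
or $y_Q$ from $y'$. By \eqref{E:Cuts},
\begin{equation}\label{E:Small}
\int_{A\text{ small}}p_Q(A)\,d\nu\le8D\delta r_Q=\ep r_Q/8.
\end{equation}

Choose the pairs independently, take independent random signs $s_Q$,
and put
\[h=\sum_{Q\in\mathcal A_k}s_Q(\1_{x_Q}-\1_{y_Q}).\]
Then $\E|h(A)|\le\min\{p(A),\sqrt{p(A)}\}$. On $V$, the function
$(\ep r_Q/2-d(x_Q,\cdot))_+$ is supported in $Q$ and vanishes at $y_Q$.
The sum of these functions with the signs $s_Q$ is $2$-Lipschitz, so
$\|h\|\ge\frac\ep4\sum r_Q$. By \eqref{E:Small}, small sets account for
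at most half of this lower bound in \eqref{E:Cuts}. Multiplying by
$2^k$ and using \eqref{E:Load}, we get
\[
\sum_{Q\in\mathcal A_k}m(Q)\lesssim
\int_{HP(A)>2^k}\min\Bigl\{P(A),\sqrt{2^kP(A)}\Bigr\}\,d\nu(A).
\]
For a fixed $A$, the sum of the integrands over $k$ is
$\lesssim P(A)\log(2H)\lesssim P(A)\log(2D)$. Integration with respect
to $\nu$ proves the lemma.
\end{proof}

By \eqref{E:Good}, \eqref{E:Classes} and Lemma~\ref{L:Test}, we have
$W\lesssim D\log(2D)m(V)$. Lemmas~\ref{L:Scheme} and~\ref{L:Taut}
complete the proof of Theorem~\ref{T:Doubling}.\qed\medskip

Applying the theorem to finite subsets and using
Theorem~\ref{T:Infinite}, we obtain the following.

\begin{corollary}\label{C:Doubling}
Let $M$ be an infinite doubling metric space, for example an infinite
subset of $\mathbb R^n$. Then $\tc(M)$ is isomorphic to a subspace of
$L_1$ if and only if $M$ embeds stochastically into trees. In that case
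$\tc(M)$ is itself isomorphic to $\ell_1$ or $L_1$.
\end{corollary}

\begin{remark}
The $n\times n$ planar grid has stochastic tree distortion of order
$\log n$; see \cite{AKPW95,AM26}. For it, Theorem~\ref{T:Doubling}
gives $c_1\gtrsim\log n/\log\log n$, which is within a factor of
$\log\log n$ of the sharp bound of \cite{GO26}. We do not know whether
the logarithm in Theorem~\ref{T:Doubling} can be removed, whether the
exponent in Theorem~\ref{T:Finite} can be taken to be $1$, or whether
Corollary~\ref{C:Doubling} holds for all separable metric spaces.
\end{remark}

\end{document}
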